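\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbf Z}
\newcommand{\C}{\mathbf C}
\newcommand{\K}{\mathbf K}
\newcommand{\V}{\mathbf V}
\newcommand{\U}{\mathbf U}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathcal E}
\newcommand{\mm}{\mathsf m}
\newcommand{\osp}{\mathfrak{osp}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title{On the Kirillov--Reshetikhin conjecture for orthosymplectic superalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Kirillov and Reshetikhin \cite{KR} used the Bethe ansatz to predict the characters of a family of simple modules for Yangians, one for each multiple of a fundamental weight. For the quantum affine algebras of classical type the prediction was proved by Chari \cite{C}. Away from the last nodes of an orthogonal or symplectic diagram, her theorem says that the module attached to a rectangle is the multiplicity free sum of the irreducibles obtained by removing dominoes from it. The conjecture is now known for all simple Lie algebras \cite{N2}, \cite{H1}, \cite{DK}, and versions of it hold for the twisted algebras \cite{H3} and for a class of Kac--Moody algebras \cite{H2}. For superalgebras of type $A$ the characters are also known, see \cite{LM}. For $\osp(M|2n)$, determinant formulas were proposed by Tsuboi \cite{T1}, \cite{T2} on the basis of the Bethe ansatz, and there are results on highest weights \cite{MR} and on oscillator modules \cite{KLO}. To our knowledge, however, the characters of the simple modules attached to rectangles have not been determined. We determine them here, for all $M\ge2$ and all rectangles.

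Let us state the result. Put $r=\lfloor M/2\rfloor$ and $\kappa=M/2-n-1$. Let $\pm\delta_k$ be the weights of $\C^{2n}$, let $\epsilon$ run over the weights of $\C^M$, and set
\[
\sum_b h_bw^b=\frac{\prod_{k=1}^n(1+we^{\delta_k})(1+we^{-\delta_k})}{\prod_\epsilon(1-we^{\epsilon})},\qquad H_b=h_b-h_{b-2}.
\]
For a partition $\mu$, let $o_\mu=\det(h_{\mu_i-i+j}-h_{\mu_i-i-j})$. To a rectangle with $a$ rows and $m$ columns, where $a\le r$ or $m\le n$, there corresponds a simple module $V_q(a,m)$ for the quantum loop superalgebra (Definition \ref{kr}). Let $P(a,m)$ be the set of partitions obtained from the rectangle by removing vertical dominoes. The direct extension of Chari's theorem, which concerns $n=0$ and $M=0$, would be
\begin{equation}\label{naive}
\ch V_q(a,m)=\sum_{\mu\in P(a,m)}o_\mu=\det(H_{m-i+j})_{1\le i,j\le a}.
\end{equation}
We prove that {\it \eqref{naive} holds if $M$ is odd, or $a\le\kappa$, or $m\le-\kappa$, and that for $a,m\ge2$ it holds in no other case.}

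When $M$ is even and $m>-\kappa$, the correct formula is an alternating sum. Set
\[
d=m+\kappa,\qquad X=\{1,\dots,a\},\qquad Y=X+d.
\]
Let $\mathcal W$ be a set of left coset representatives for the permutations of $(X\setminus Y)\cup(Y\setminus X)$, modulo those which preserve $X\setminus Y$. We let them fix $X\cap Y$, and put
\begin{equation}\label{S}
S(a,m)=\sum_{w\in\mathcal W}\sgn(w)\det\bigl(H_{w(y)-w(x)-\kappa}\bigr)_{x\in X,\,y\in Y}.
\end{equation}
The term $w=1$ is the determinant in \eqref{naive}. We show that {\it $\ch V_q(a,m)=S(a,m)$, unless $a=r$ and $m>n$.} For these exceptional rectangles $S(a,m)$ is the sum of two simple characters, and we give a product formula for their difference. The proof yields the $q$-characters as well. We state the results in terms of characters because finite-dimensional modules over these superalgebras need not be completely reducible. We do not treat $\osp(1|2n)$, which has no isotropic roots.

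The plan is as follows. In Section 2 we express simple characters through the cohomology of quiver moduli and show that they are compatible with mutation. In Section 3 we combine this with a theorem of Hernandez and Leclerc \cite{HL} to produce simple characters from the dual canonical basis. In Section 4 we mutate the quiver of an ordinary group of type $A$ or $D$, of large rank, until it contains that of $\osp(M|2n)$. The sum \eqref{S} then appears as an extremal vector for a Levi subgroup. Section 5 deals with the exceptional rectangles.

Several ideas are borrowed. Hecke correspondences and the intersection form are used as in \cite{N1}, the link between simple modules and framed quiver moduli is suggested by \cite{Ne}, and the correction of generators by invertible series follows \cite{GT}. The mutation argument is modelled on \cite{DWZ}; for ordinary algebras, compatibility of simple characters with mutation appears in \cite{Q}, \cite{KK}. Changing the parity of a long tail of the Dynkin diagram is the idea of super duality \cite{CLW}, \cite{KLO}.

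\section{The quiver case}

This section attaches a series to any framed quiver, identifies it with a simple character when the quiver comes from a quantum loop superalgebra, and describes its behaviour under mutation. Cohomology has coefficients in $\K=\C(q)$, where $q$ is an indeterminate. For a variety $Z$, let $\iota(Z)$ be the rank of $H^*_c(Z)\to H^*(Z)$.

Let $\Gamma$ be a locally finite quiver without loops, with vertex set $\Gamma_0\sqcup\{\infty\}$ and $a_{uv}$ arrows from $u$ to $v$. Put $\langle u,v\rangle=a_{uv}-a_{vu}$. For a finitely supported $\nu\in\Z_{\ge0}^{\Gamma_0}$, let $\M_\nu$ be the moduli space of representations $V$ with $V_\infty=\C$ and $\dim V_v=\nu_v$ which are generated by $V_\infty$. It is smooth, is projective over the affine quotient, and carries tautological bundles $V_v$, \cite{Ki}. Scaling the arrows contracts the affine quotient to a point. Hence $\M_\nu$ has the same cohomology as its projective subvariety $\mathcal L_\nu$ of nilpotent representations, and this cohomology is pure. Let $L_\nu$ be the image of $H^*_c(\M_\nu)$ in $H^*(\M_\nu)$, and let $L=\bigoplus L_\nu$.

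Write $V_u^{\rm in}=\bigoplus_{v\to u}V_v$ and $V_u^{\rm out}=\bigoplus_{u\to v}V_v$. For $u\in\Gamma_0$, consider the variety of surjections $V'\to V$ whose kernel is a line $\ell$ at $u$, with its projections $p$ to $\M_\nu$ and $p'$ to $\M_{\nu+u}$. Through $p$ it is the bundle of hyperplanes in $\ker(V_u^{\rm in}\to V_u)$. Through $p'$ it is the zero scheme, of the expected dimension, of the map $\ell\to V_u^{\rm out}$ on $\mathbf P(V'_u)$. Let $\theta=c_1(\ell)$, and let $c(V,x)=\prod(x-\xi)$, the product over the Chern roots of $V$. Then
\begin{equation}\label{push}
p_*\phi(\theta)=\Res_x\phi(x)\frac{c(V_u,x)}{c(V_u^{\rm in},x)},\qquad
p'_*\phi(\theta)=\pm\Res_x\phi(x)\frac{c(V_u^{\rm out},x)}{c(V_u,x)},
\end{equation}
where in each case the bundles are those of the target.

\begin{lem}\label{gen}
Let $\nu\ne0$. No non-zero class in $H^*(\M_\nu)$ is killed by all the operators $p_*\theta^kp'^*$. The images of the operators $p'_*\theta^kp^*$ on compactly supported cohomology span $H^*_c(\M_\nu)$.
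\end{lem}
\begin{proof}
By the projective bundle formula, such a class is killed by every $p'^*$. Iterating the correspondences from the point $\M_0$ gives finitely many smooth projective varieties whose images cover $\mathcal L_\nu$, and the class vanishes on all of them. By \cite[Proposition 8.2.5]{D}, the kernel of this pullback on $H^j(\mathcal L_\nu)$ is the part of weight less than $j$, which is zero. The second statement is the Poincar\'e dual of the first.
\end{proof}

Give each vertex a parity, with $\infty$ even. Put $\varepsilon_{uv}=-1$ if $u$ and $v$ are both odd, and $\varepsilon_{uv}=1$ otherwise. For $u\in\Gamma_0$ and any vertex $v$, choose $\zeta_{uv}\in\K((x))$ of order $\langle u,v\rangle$, such that
\[
\zeta_{uv}(x)\zeta_{vu}(-x)=1,\qquad \zeta_{uu}(0)=-\varepsilon_{uu}\qquad(u,v\in\Gamma_0).
\]
One possible choice is $\pm x^{\langle u,v\rangle}$ with suitable signs. We can write
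\[
\zeta_{uv}(x)=\varepsilon_{uv}\,\omega_{vu}(-x)/\omega_{uv}(x)
\]
with $\omega_{uv}$ of order $a_{vu}-\delta_{uv}$. Indeed, for $u\neq v$ one of the two series determines the other, and we take $\omega_{uu}=x^{-1}(-\varepsilon_{uu}\zeta_{uu})^{-1/2}$.

Let $p_{v,k}$ be the $k$-th power sum of the Chern roots of $V_v$, with $p_{v,0}=\nu_v$. By Lemma \ref{gen} and \eqref{push}, every element of $L_\nu$ is a polynomial $\Phi$ in the $p_{v,k}$. Let $\Phi[\pm x_u]$ be the result of replacing each $p_{u,k}$ by $p_{u,k}\pm x^k$. For $\phi\in\K[[x]]$ define
\begin{align*}
E_u(\phi)\Phi&=\Res_x\ \phi(x)\,\Phi[+x_u]\prod_{v,\xi}\omega_{uv}(x-\xi)^{-1}\in L_{\nu-u},\\
F_u(\phi)\Phi&=\Res_x\ \phi(x)\,\Phi[-x_u]\prod_{v,\xi}\varepsilon_{uv}\,\omega_{vu}(\xi-x)\in L_{\nu+u}.
\end{align*}
Here $v$ runs over all vertices and $\xi$ over the Chern roots of $V_v$ on the target. By \eqref{push}, these are the operators $p_*\phi(\theta)p'^*$ and $p'_*\phi(\theta)p^*$, with $\phi$ multiplied by an invertible series with tautological coefficients. So they are well defined. Lemma \ref{gen} shows that the $F_u(\phi)$ generate $L$ from $1\in L_0$, and that only $L_0$ is killed by all the $E_u(\phi)$.

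\begin{prop}\label{rel}
Put $\psi_u(x)=\prod_{v,\xi}\zeta_{uv}(x-\xi)$. Then
\begin{gather*}
[p_{v,k},F_u(\phi)]=\delta_{uv}F_u(x^k\phi),\qquad [p_{v,k},E_u(\phi)]=-\delta_{uv}E_u(x^k\phi),\\
E_u(\phi)F_v(\phi')-\varepsilon_{uv}F_v(\phi')E_u(\phi)=-\delta_{uv}\varepsilon_{uu}\Res_x\phi\phi'\psi_u .
\end{gather*}
The numbers $\iota(\M_\nu)$ depend on $\Gamma$ only through $\langle\ ,\ \rangle$.
\end{prop}
\begin{proof}
The first two relations are clear. Use the variable $x$ for $E_u$ and $x'$ for $F_v$. The two terms of the third relation are double residues of the same expression. It contains a factor $\varepsilon_{uv}\omega_{uv}(x-x')$, which is expanded in powers of $x$ in the first term and in powers of $x'$ in the second. The expansions agree if $u\ne v$, and differ by $-\varepsilon_{uu}\sum_{k\in\Z}x^kx'^{-k-1}$ if $u=v$.

By the remarks above, $\dim L_\nu$ is the rank of the matrix with entries $E\cdots EF\cdots F\,1\in L_0$, where both monomials have degree $\nu$. The relations compute these entries from the $\zeta_{uv}$ and the parities alone.
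\end{proof}

The same rank gives the dimensions of any simple module for these relations which is generated by a vector killed by the $E_u(\phi)$ and the $p_{v,k}$.

Now let $(b_{ij})=((\alpha_i,\alpha_j))_{i,j\in I}$ be a non-degenerate symmetric integer matrix. Let $\U_q$ be the superalgebra with commuting generators $K_i^{\pm1}$, $\mathbf h_{i,k}$ ($k\ne0$) and generators $x^\pm_{i,k}$ ($k\in\Z$), the latter being odd exactly when $b_{ii}=0$, subject to
\begin{gather*}
K_ix^\pm_{j,s}K_i^{-1}=q^{\pm b_{ij}}x^\pm_{j,s},\qquad
[\mathbf h_{i,k},x^\pm_{j,s}]=\pm\frac{[kb_{ij}]_q}{k}x^\pm_{j,k+s},\\
[x^+_{i,k},x^-_{j,s}]=\delta_{ij}\frac{\psi^+_{i,k+s}-\psi^-_{i,k+s}}{q-q^{-1}}.
\end{gather*}
The brackets are supercommutators, and
\[
\psi_i^\pm(Z)=\sum_{k\ge0}\psi^\pm_{i,\pm k}Z^{\mp k}=K_i^{\pm1}\exp\Bigl(\pm(q-q^{-1})\sum_{k>0}\mathbf h_{i,\pm k}Z^{\mp k}\Bigr).
\]
The quantum loop superalgebra is a quotient of $\U_q$ by relations among the $x^+$ and among the $x^-$. Its simple highest weight modules are also simple highest weight modules for $\U_q$, so those relations will not be needed.

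For a weight $\mu$ with all $(\mu,\alpha_i)\in\Z$, and $c\in\Z$, set
\[
\Psi(\mu,c)=\Bigl(\frac{q^{(\mu,\alpha_i)}Z-q^c}{Z-q^{c+(\mu,\alpha_i)}}\Bigr)_{i\in I}.
\]
Let $\Psi$ be a product of such tuples. There is a unique simple module $V_q(\Psi)$ generated by a vector which is killed by the $x^+_{i,k}$, and on which $\psi_i^+$ and $\psi_i^-$ act by the expansions of $\Psi_i$ at $\infty$ and $0$. Let $\Gamma_0=I\times\Z$, with an arrow $(j,c)\to(i,c-b_{ij})$ whenever $b_{ij}\ne0$. Join $\infty$ to it so that $\langle\infty,(i,c)\rangle$ is the order of the pole of $\Psi_i$ at $q^c$, zeros being counted negatively.

\begin{prop}\label{loop}
For this quiver $V_q(\Psi)\cong L$, and the $\psi_i^\pm$ have generalized eigenvalue $\Psi\prod\Psi(-\alpha_i,c)^{\nu_{i,c}}$ on $L_\nu$.
\end{prop}
\begin{proof}
Let $\psi^\pm_i(Z)$ act by the two expansions of
\[
\Psi_i(Z)\prod_{(j,c),\,\xi}\frac{q^{-b_{ij}}Z-q^ce^\xi}{Z-q^{c-b_{ij}}e^\xi}.
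\]
At $Z=q^{c'}e^x$ this is $\psi_{(i,c')}(x)$ for an admissible choice of the $\zeta_{uv}$. Put
\[
x^-_{i,k}=\sum_cF_{(i,c)}(q^{ck}e^{kx}),\qquad x^+_{i,k}=\frac{-\varepsilon_{ii}}{q-q^{-1}}\sum_cE_{(i,c)}(q^{ck}e^{kx}).
\]
The relations of $\U_q$ follow from Proposition \ref{rel} and the residue theorem. On a given weight space only finitely many $c$, and a finite jet of $\phi$, contribute. By the Chinese remainder theorem, $E_{(i,c)}(\phi)$ and $F_{(i,c)}(\phi)$ therefore act there as linear combinations of the $x^\pm_{i,k}$. So $L$ is generated by $1$ and has no other singular vectors.
\end{proof}

\begin{defn}
A {\it chart} consists of a group of Laurent monomials, multiplicatively independent monomials $y_v$, and homomorphisms $g_v$ from the group to $\Z$, indexed by a set of vertices. We require that $\langle u,v\rangle=g_v(y_u)$ be skew-symmetric, and that each monomial be killed by almost all $g_v$. For a monomial $\mm$, put $\langle\infty,v\rangle=g_v(\mm)$ and
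\[
\Theta(\mm)=\mm\sum_\nu\iota(\M_\nu)\,y^\nu .
\]
A Laurent polynomial is {\it simple} if it is a scalar multiple, possibly zero, of some $\Theta(\mm)$.
\end{defn}

\begin{lem}\label{face}
Suppose that $\Theta(\mm)$ is a Laurent polynomial, and let $k$ be a vertex. The terms with $\nu_k$ minimal, and the terms with $\nu_k$ maximal, form simple polynomials for the chart with $k$ deleted.
\end{lem}
\begin{proof}
The minimum is $0$, and that case is clear. Let $L'$ be the part of $L$ with $\nu_k$ maximal. It is a module for the $p_{v,j}$ and the $E_u$, $F_u$ with $u\ne k$. Any non-zero submodule contains a homogeneous vector killed by all $F_u$, including $F_k$, and by all $p_{v,j}$ with $j>0$. Since $L$ is simple, the $E_u$ generate $L$ from this vector. Hence those with $u\ne k$ generate $L'$. Thus $L'$ is simple, and the $p_{k,j}$ with $j>0$ vanish on it.

Choose a non-zero vector in some $L_{\nu'}\subset L'$ which is killed by the $E_u$ ($u\neq k$) and the $p_{v,j}$ ($j>0$). After shifting degrees by $\nu'$, the module $L'$ satisfies the relations of Proposition \ref{rel} for the smaller quiver, with $\zeta_{u\infty}$ replaced by $\zeta_{u\infty}\prod_v\zeta_{uv}^{\nu'_v}$. This has order $-g_u(\mm y^{\nu'})$, so the character of $L'$ is $\Theta(\mm y^{\nu'})$.
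\end{proof}

Write $[c]_+=\max(c,0)$. The {\it mutation} of a chart at $k$ is given by $y'_k=y_k^{-1}$, $g'_k=-g_k$ and
\[
y'_v=y_vy_k^{[\langle k,v\rangle]_+},\qquad g'_v=g_v+[\langle k,v\rangle]_+\,g_k\qquad(v\ne k).
\]
Let $\mu_k$ be the substitution $\mm\mapsto\mm(1+y_k)^{g_k(\mm)}$.

\begin{prop}\label{mut}
Let $Q$, $Q'$ be Laurent polynomials with $Q=\mu_k(Q')$. If $Q$ is simple, then $Q'$ is simple for the mutated chart.
\end{prop}
\begin{proof}
We may assume $Q=\Theta(\mm)$. Choose the quiver $\Gamma$ of $\mm$ without $2$-cycles through $k$. Form $\Gamma^\circ$ by deleting $k$ and adding an arrow $u\to v$ for each path $u\to k\to v$. Form $\Gamma'$ from $\Gamma^\circ$ by restoring $k$ with its arrows reversed. Then $\Gamma'$ is a quiver for $\mm'=\mm y_k^{[-g_k(\mm)]_+}$ in the mutated chart.

Fix the dimensions $\nu^\circ$ away from $k$. Let $A=V^{\rm in}_k$ and $B=V^{\rm out}_k$, formed in $\Gamma$, have ranks $e$ and $f$. Let $Z_j$ and $Z'_j$ be the moduli spaces for $\Gamma$ and $\Gamma'$ with $\nu_k=j$. We shall prove that
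\begin{equation}\label{m1}
\sum_j\iota(Z_j)y^j=(1+y)^{e-f}\sum_j\iota(Z'_{f-j})y^j .
\end{equation}
Since $e-f=g_k(\mm y^{\nu^\circ})$ and $\mm'(y')^{\nu^\circ}=\mm y^{\nu^\circ}y_k^f$, this says that $\Theta(\mm)=\mu_k\Theta'(\mm')$ on each coset of $y_k^{\Z}$, which is enough.

On the moduli space $Z^\circ$ of $\Gamma^\circ$, the added arrows form a map $\gamma:A\to B$ whose entries are independent coordinates. Then $Z_j$ is the space over $Z^\circ$ of subspaces of codimension $j$ in $A$ which lie in $\ker\gamma$. Let $Z_j^-$ be the space of $j$-dimensional subspaces of $B$ which contain $\operatorname{im}\gamma$. Both are smooth, and projective over $Z^\circ$. Over the connected stratum where $\gamma$ has rank $s$, both are Grassmann bundles. By the decomposition theorem, the direct images of their constant sheaves are sums of shifted intersection complexes of these strata, with trivial coefficients. The multiplicities are obtained from the total dimensions of the stalks by inverting a fixed unitriangular matrix. The generating functions in $j$ of these dimensions are $y^s(1+y)^{e-s}$ and $y^s(1+y)^{f-s}$. As the rank of $H^*_c\to H^*$ is additive on direct sums of complexes, we get
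\begin{equation}\label{m2}
\sum_j\iota(Z_j)y^j=(1+y)^{e-f}\sum_j\iota(Z^-_j)y^j .
\end{equation}

Next we claim that
\begin{equation}\label{m3}
\iota(Z'_{f-j})\le\iota(Z_j^-).
\end{equation}
On $Z'=Z'_{f-j}$ we have $\gamma$, a surjection $\beta:B\to V_k$, and a map $\alpha:V_k\to A$. The pair $(\alpha,\beta\gamma)$ is a transverse section of the sum of a bundle and its dual. Its zero locus is identified with $Z_j^-$ by taking $\ker\beta$. Hence $W=\operatorname{tr}(\alpha\beta\gamma)$ is a Morse--Bott function with critical locus $Z_j^-$, and the negative bundle of $\operatorname{Re}W$ is orientable. Let $i$ be the inclusion of $W^{-1}(0)$. It follows that $\varphi=i^*R\Gamma_{\operatorname{Re}W\ge0}\K$ is a shift of the constant sheaf on $Z_j^-$. Since $i^!\K\to i^*\K$ factors through $\varphi$, the composite
\[
H^*_c(i^!\K)\to H^*_c(Z')\to H^*(Z')\to H^*(i^*\K)
\]
has rank at most $\iota(Z_j^-)$. The last map is injective, because $W$ vanishes on the nilpotent locus. The first is its transpose, so it is surjective. This proves \eqref{m3}.

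At $y=1$, \eqref{m2} and \eqref{m3} give $\sum\iota(Z'_j)\le2^{f-e}\sum\iota(Z_j)$. Apply the same argument to $\Gamma'$. The quiver $\Gamma''$ differs from $\Gamma$ only by $2$-cycles, so Proposition \ref{rel} gives the opposite inequality. Thus \eqref{m3} is an equality for all $j$, and \eqref{m1} follows.
\end{proof}

\section{The simply laced case}

Here we obtain a supply of simple polynomials from the dual canonical basis. Let $G$ be a simply connected, simply laced simple group with lowering operators $f_i$. Put $x_i(t)=\exp(tf_i)$, and let $\mathcal N$ be the subgroup generated by these elements.

Let $\mathbf i=(i_1,\dots,i_p)$ be a word in the nodes of a simply laced diagram, with variables $t_1,\dots,t_p$. Write $a_k$ for the exponent of $t_k$ in a monomial, and $k^+$ for the next position after $k$ carrying the letter $i_k$. The {\it chart of $\mathbf i$} has a vertex for each $k$ such that $k^+$ exists, with
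\begin{equation}\label{word}
y_k=t_{k^+}/t_k,\qquad g_k=a_k+a_{k^+}-\sum_{k<j<k^+,\ i_j\sim i_k}a_j .
\end{equation}
A chart {\it extends} that of $\mathbf i$ if it has further variables and vertices, and each further vertex either involves no $t_j$ or has the form
\[
y=y^0/t_k,\qquad g=g^0+a_k-\sum_{j>k,\ i_j\sim i_k}a_j ,
\]
where $k$ is the last position of its letter and $y^0$, $g^0$ involve no $t_j$.

\begin{lem}\label{braid}
Let $\mathbf i'$ be obtained from $\mathbf i$ by braid and commutation moves, with the change of variables given by the corresponding relations among the $x_i(t)$. Let $Q(t)=Q'(t')$, where $Q$ is a polynomial function of $x_{i_1}(t_1)\cdots x_{i_p}(t_p)$ and the further variables. If $Q$ is simple for a chart extending that of $\mathbf i$, then $Q'$ is simple for the corresponding extension for $\mathbf i'$.
\end{lem}
\begin{proof}
Commutations change nothing. For a move $(i,j,i)\to(j,i,j)$, number the three variables $1,2,3$, and let $k$ be the vertex with $y_k=t_3/t_1$. The change of variables is
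\[
(t'_1,t'_2,t'_3)=\Bigl(\frac{t_2t_3}{t_1+t_3},\,t_1+t_3,\,\frac{t_1t_2}{t_1+t_3}\Bigr)=\mu_k(\mm_1,\mm_2,\mm_3),
\]
where $(\mm_1,\mm_2,\mm_3)=(t_2t_3/t_1,t_1,t_2)$. Let $a'_j$ be the exponents with respect to the $\mm_j$. Then $y'_k=\mm_3/\mm_1$ and $g'_k=a'_1-a'_2+a'_3$. For the other vertices whose $y$ involves these three variables, mutation at $k$ changes the relevant part of $(y,g)$ as follows:
\begin{align*}
(t_1,\,a_1)&\mapsto(\mm_2,\,a'_2-a'_1),& (t_3^{-1},\,a_3)&\mapsto(\mm_2^{-1},\,a'_2-a'_3),\\
(t_2,\,a_2-a_1)&\mapsto(\mm_1,\,a'_1),& (t_2^{-1},\,a_2-a_3)&\mapsto(\mm_3^{-1},\,a'_3).
\end{align*}
The remaining vertices are unchanged, and involve the three variables only through $a_1+a_3=a'_2$ and $a_2=a'_1+a'_3$. So the mutated chart is that of $\mathbf i'$, and Proposition \ref{mut} applies.
\end{proof}

\begin{prop}\label{can}
Let $\phi$ belong to the dual canonical basis of $\C[\mathcal N]$ and let $\mathbf i$ be a reduced word. Then $\phi(x_{i_1}(t_1)\cdots x_{i_p}(t_p))$ is simple for the chart of $\mathbf i$.
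\end{prop}
\begin{proof}
By Lemma \ref{face}, setting the last variable equal to zero preserves simplicity. By Lemma \ref{braid}, it is then enough to treat one reduced word for the longest element. We take one adapted to an orientation of the diagram. Let $\Delta_k$ be the flag minor of extremal weight $s_{i_1}\cdots s_{i_k}\varpi_{i_k}$. Let $k(j)$ be the last position before $k$ carrying the letter $j$, with $\Delta_{k(j)}=1$ if there is none, and put $Y_k=\Delta_k/\Delta_{k(i_k)}$.

By \cite[Theorem 6.1]{HL}, a dual canonical basis element, written in the $Y_k$, is the truncated $q$-character of a simple module for the quantum loop algebra of $G$. The truncation keeps the monomials reached from the highest one by the inverse root monomials
\[
y_k=Y_k^{-1}Y_{k^+}^{-1}\prod_{k<j<k^+,\ i_j\sim i_k}Y_j .
\]
At the vertex corresponding to $y_k$, the $\ell$-weight $Y_{k^+}$ has a pole and $Y_k$ has a zero. By Proposition \ref{loop}, the element is therefore simple for the chart with these $y_k$ in which $-g_k$ is the exponent of $\Delta_k$. Multiplying by a Laurent monomial in the frozen minors, those for which $k^+$ does not exist, preserves this property.

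The twist automorphism permutes the dual canonical basis localized at the frozen minors \cite[Theorem 6.1]{KO}. By the Chamber Ansatz \cite[Theorem 1.4]{BZ}, the parameters of $x_{i_p}(t_p)\cdots x_{i_1}(t_1)$ are
\[
t_k=\Delta_k^{-1}\Delta_{k(i_k)}^{-1}\prod_{j\sim i_k}\Delta_{k(j)},
\]
with the minors evaluated at the inverse twist of that element. This invertible monomial substitution turns the chart above into \eqref{word}. Finally, the basis is stable under the anti-automorphism fixing the $x_i(t)$, so the order of the product may be reversed.
\end{proof}

We shall use three standard facts. Let $V$ be an irreducible $G$-module. For $v\in V$ and $u\in\mathcal N$, let $\phi_v(u)$ be the coefficient of the lowest weight vector in $uv$.
\begin{enumerate}
\item[(B1)] If $v$ is in the upper global basis of $V$, then $\phi_v$ is in the dual canonical basis, \cite{Ka}.
\item[(B2)] The kernel of any Chevalley generator on $V$ is spanned by part of the upper global basis. The highest non-zero divided power of a generator takes a basis vector to a basis vector, \cite[\S5]{Ka}.
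\item[(B3)] A matrix coefficient between two extremal weight vectors, if it is non-zero on $\mathcal N$, is a multiple of a dual canonical basis element, \cite[Lemma 9.1.1]{KKKO}.
\end{enumerate}

\section{The orthosymplectic case}

We now define the modules $V_q(a,m)$ and compute their characters. Fix $M\ge2$ and $n\ge1$, and put $l=n+r$. Let $(\eta_1,\dots,\eta_l)=(\delta_1,\dots,\delta_n,\epsilon_1,\dots,\epsilon_r)$ be an orthogonal basis with $(\delta_k,\delta_k)=-1$ and $(\epsilon_j,\epsilon_j)=1$. The simple roots of $\osp(M|2n)$ are $\alpha_i=\eta_i-\eta_{i+1}$ for $i<l$, together with $\alpha_l=\eta_{l-1}+\eta_l$ if $M$ is even and $\alpha_l=\eta_l$ if $M$ is odd. The isotropic ones are $\alpha_n$ and, if $M=2$, also $\alpha_{n+1}$. Put $c_i=\sum_{k\le i}(\eta_k,\eta_k)$, except that $c_l=c_{l-1}$ if $M$ is even. The first $l$ of the $\ell$-weights of the vector representation are
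\[
\Psi_{k,c}=\Psi(\eta_1,2c)\prod_{i<k}\Psi(-\alpha_i,c_i+2c).
\]

\begin{defn}\label{kr}
Let $a,m\ge1$, with $a\le r$ or $m\le n$. Fill the box in row $i$ and column $j$ of the $a\times m$ rectangle with $k(i,j)=j$ if $j\le n$, and with $k(i,j)=n+i$ otherwise. The Kirillov--Reshetikhin module is
\[
V_q(a,m)=V_q\Bigl(\prod_{i,j}\Psi_{k(i,j),\,j-i}\Bigr).
\]
Its highest weight is $\lambda=\sum_{i,j}\eta_{k(i,j)}$.
\end{defn}

This is the usual highest $\ell$-weight of a rectangular fusion of vector representations. For $m\le n$ the product telescopes to a single $\Psi(\lambda,c)$, a $q$-string of length $a$ at the node $m$. Our main result is the following.

\begin{thm}\label{main}
\begin{enumerate}
\item[(i)] If $M$ is odd or $m\le-\kappa$, then \eqref{naive} holds.
\item[(ii)] If $M$ is even and $m>-\kappa$, and if $a<r$ or $m\le n$, then $\ch V_q(a,m)=S(a,m)$.
\end{enumerate}
\end{thm}

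\begin{cor}
Formula \eqref{naive} also holds if $a\le\kappa$. It fails if $M$ is even, $a>\kappa$, $m>-\kappa$ and $a,m\ge2$.
\end{cor}
\begin{proof}
We may assume that $M$ is even and $d>0$. If $w\in\mathcal W$ is non-trivial, then $wY$ contains an element at most $a$. When $a\le\kappa$, the corresponding column of the determinant is zero.

Now let $a>\kappa$ and $a,m\ge2$. Suppose first that $a=r$ and $m>n$. The right side of \eqref{naive} is invariant under $\epsilon_r\mapsto-\epsilon_r$, but the image of $\lambda$ is not below $\lambda$, so \eqref{naive} fails. In the other cases we use (ii). Grade characters by the sum of the coordinates of a weight. Among the non-trivial terms of \eqref{S}, the bound $\sum wY-\sum wX-a\kappa$ for the degree is largest only for the transposition of $\max(X\setminus Y)$ and $\min(Y\setminus X)$. Up to sign, this term is the Jacobi--Trudi determinant of a skew shape with $a$ rows. The rows have length $a-1-\kappa$ or $m$ if $d\ge a$, and length between $m-2$ and $m$ if $d<a$. Its part of top degree is the skew Schur function for $\mathfrak{gl}(r|n)$. This is non-zero, because the shape has at most $r$ rows or has all rows of length at most $n$.
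\end{proof}

We turn to the proof of the theorem. The second equality in \eqref{naive} is formal, as in \cite{CK}. Multiply the identity
\[
\sum_\mu o_\mu s_\mu(w_1,w_2,\dots)=\prod_{i\le j}(1-w_iw_j)\prod_i\sum_bh_bw_i^b
\]
of \cite{KT} by $\prod_{i<j}(1-w_iw_j)^{-1}$, which is the sum of the Schur functions with even columns, and take the coefficient of $s_{(m^a)}$.

We first write down the chart of the superalgebra. Let $z$ run over $\Z$ if $M$ is even and over $\frac12\Z$ if $M$ is odd. The variables are $s_{k,z}$ ($1\le k\le n$) and $\tau_{i,z}$ ($n\le i\le l$). The vertices are the symbols $[i,z]$, $1\le i\le l$, and
\[
y_{i,z}=\begin{cases}s_{i+1,z}/s_{i,z}& \text{if }i<n,\\ \tau_{i,z+1}/(\tau_{i,z}s_{n,z})&\text{if $\alpha_i$ is isotropic},\\ \tau_{i,z+1/2}/\tau_{i,z}&\text{if }\alpha_i=\eta_l,\\ \tau_{i,z+1}/\tau_{i,z}&\text{otherwise.}\end{cases}
\]
Write $g=\sum g_{i,z}\cdot[i,z]$ and $[0,z]=0$, and write $j\sim i$ if $j\ne i$ and $b_{ij}\ne0$. Put
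\begin{align*}
g(s_{k,z})&=[k,z]-[k,z-1]+[k-1,z]-[k-1,z+1],\\
g(\tau_{n,z})&=[n,z-1]-\sum_{j\sim n,\ j>n}[j,z],\\
g(\tau_{i,z})&=[i,z]+[i,z-1]-\sum_{j\sim i,\ j<i}[j,z-1]-\sum_{j\sim i,\ j>i}[j,z]\qquad(i>n),
\end{align*}
with two modifications. If $M$ is odd, then
\[
g(\tau_{l,z})=[l,z]+[l,z-\tfrac12]-[l-1,z-\tfrac12]-[l-1,z-1].
\]
If $M=2$, then $g(\tau_{l,z})=[l,z-1]-[n,z]$, and $[l,z]-[l,z-1]$ is added to $g(s_{n,z})$.

Call this chart $\Xi$, and identify $[i,z]$ with $(i,c_i-2z)\in I\times\Z$. Substitution shows that for the vertex $(j,c)$ we have
\[
g(y)=\sum_i\bigl((i,c-b_{ij})-(i,c+b_{ij})\bigr).
\]
So the quiver of $\Xi$ is a union of components of the quiver in Proposition \ref{loop}. Moreover, for
\[
\beta_{k,z}=s_{1,z}\,y_{1,z}\cdots y_{k-1,z},
\]
$g(\beta_{k,z})$ is the divisor of poles minus zeros of $\Psi_{k,-z}$.

Next we define the candidate for the $q$-character. A {\it route} is a sequence of nodes $(j_1,j_2,\dots)$ of the following kind. For odd $M$ it is $(n,\dots,l-1,l,l-1,\dots,n)$. For even $M$ it is $(n,\dots,l-1,l,l-2,\dots,n)$, or the same sequence with $l-1$ and $l$ exchanged. For $y\in\Z$ and $x\in\kappa+\Z$, let
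\[
J_{x,y}=\sum\prod_p\tau_{j_p,z_p}.
\]
The sum is over routes and over sequences $y=z_1\ge z_2\ge\cdots$ ending at $x$, with $z_p>z_{p+1}$ whenever $j_p>j_{p+1}$. For odd $M$, we require the $z_p$ before the node $l$ to be integers and those after it to be non-integers. With $E_{z,z'}$ denoting matrix units, put
\begin{equation}\label{T}
\E_k=1+\sum_zs_{k,z}E_{z,z+1},\qquad \E=\E_n\cdots\E_1,\qquad T=\E^tJ\E .
\end{equation}
From now on $X$ and $Y=X+d$ are translated together, so that $Y\subset\Z$. Set
\[
D=\det(T_{x,y})_{x\in X,y\in Y}\quad\text{or}\quad D=\sum_{w\in\mathcal W}\sgn(w)\det(T_{w(x),w(y)})_{x\in X,y\in Y},
\]
the second when $M$ is even and $d>0$, and the first otherwise.

Give $s_{k,z}$ the weight $\delta_k$, and give $\tau_{i,z}$ the unique weight proportional to $z$ for which $y_{i,z}$ has weight $-\alpha_i$. This defines $\ch$ on Laurent polynomials. The {\it degree} of a monomial is the sum of the coordinates of its weight. We order weights by degree and then lexicographically, so that all $\alpha_i$ are positive.

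\begin{lem}\label{lead}
\begin{enumerate}
\item[(i)] $\Omega_x=T_{x,x+\kappa}$ is a monomial whose weight is independent of $x$. We have $g(\Omega_x)=0$ and $\ch(T_{x,y}/\Omega_x)=H_{y-x-\kappa}$.
\item[(ii)] $D$ has a unique monomial $\mm$ of largest weight. Its coefficient is $1$, and for some integer $z_0$ we have $\mm=\prod_{x\in X}\Omega_x\prod_{i,j}\beta_{k(i,j),\,z_0+i-j}$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $\xi_j=e^{\epsilon_j}$. Label the gaps between consecutive nodes of a route by $\xi_1,\dots,\xi_r,\xi_r^{-1},\dots,\xi_1^{-1}$; for even $M$, omit $\xi_r^{-1}$ on the first route and $\xi_r$ on the second. The character of a term of $J_{x,y}$ is the product of the labels raised to the powers $z_p-z_{p+1}$. Hence $\sum_yw^{y-x}\ch J_{x,y}$ is the product of
\[
\prod_{j<r}\frac{w\xi_j^{-1}}{(1-w\xi_j)(1-w\xi_j^{-1})}
\]
with
\[
\frac1{1-w\xi_r}+\frac{w\xi_r^{-1}}{1-w\xi_r^{-1}}=\frac{1-w^2}{(1-w\xi_r)(1-w\xi_r^{-1})}\quad\text{or}\quad\frac{(w\xi_r^{-1})^{1/2}(1+w)}{(1-w\xi_r)(1-w\xi_r^{-1})},
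\]
according as $M$ is even or odd. Passing to $T$ multiplies this by $\prod_k(1+we^{\delta_k})(1+w^{-1}e^{\delta_k})$. This gives the character of $T_{x,y}$. It also shows that $\Omega_x$ is $\prod_ks_{k,x-k}$ times the term of the first route which ends at $x-n$ and has all its gaps minimal. For this monomial the formulas for $g$ telescope to zero.

By the same computation, the terms of $T_{x,y}/\Omega_x$ have degree at most $b=y-x-\kappa$. Those of degree $b$ differ from $\Omega_x$ only in the right-hand factor $\E$ and in the gaps labelled $\xi_j$. Their sum is
\[
\sum\beta_{k_1,y-1}\beta_{k_2,y-2}\cdots\beta_{k_b,y-b},
\]
over $k_1\le\dots\le k_b\le l$ with no index $\le n$ repeated. The terms of $D$ with $w$ non-trivial have smaller degree than $am$, after division by $\prod\Omega_x$. By the Lindstr\"om--Gessel--Viennot lemma, the part of $D/\prod\Omega_x$ of degree $am$ is therefore the sum over the semistandard $\mathfrak{gl}(r|n)$ tableaux of rectangular shape, in which an entry $k$ in the box $(i,j)$ contributes $\beta_{k,z_0+i-j}$. The unique tableau of largest weight is that of Definition \ref{kr}.
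\end{proof}

Suppose we know that $D$ is simple for $\Xi$. Then $D=\Theta(\mm)$. By Proposition \ref{loop}, this is the $q$-character of $V_q(a,m)$ up to a shift of the spectral parameter, and Lemma \ref{lead}(i) gives Theorem \ref{main}. To prove simplicity we realize $D$ on an ordinary group.

Let $N$ be large and $R=N+r$. Let $\V$ have basis $e_1,\dots,e_R,\bar e_R,\dots,\bar e_1$, and the bilinear form with $(e_j,\bar e_j)=(-1)^j$, symmetric for even $M$ and alternating for odd $M$.
\begin{itemize}
\item For even $M$, let $G={\rm Spin}(\V)$. For $j<R$, $f_j$ sends $e_j\mapsto e_{j+1}$ and $\bar e_{j+1}\mapsto\bar e_j$, while $f_R$ sends $e_{R-1}\mapsto\bar e_R$ and $e_R\mapsto\bar e_{R-1}$. Put $\bar f_j=f_j$.
\item For odd $M$, let $G=SL(\V)$, with $f_j:e_j\mapsto e_{j+1}$ and $\bar f_j:\bar e_{j+1}\mapsto\bar e_j$ for $j<R$, and $f_R=\bar f_R:e_R\mapsto\bar e_R$.
\end{itemize}
In both cases $(f_jv,v')=-(v,\bar f_jv')$. For $0<z\le N$ define the {\it column}
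\[
u_z=\exp(t_{R,z}f_R)\exp(t_{R-1,z}f_{R-1})\cdots\exp(t_{\lceil z\rceil,z}f_{\lceil z\rceil}),
\]
with $\bar f_j$ in place of $f_j$ when $z\notin\Z$. Let $u$ be the product of the $u_z$ in increasing order of $z$. Its word is reduced, since each column is a minimal coset representative modulo the subgroup generated by the letters of the later columns.

Write $\V=\V^+\oplus U\oplus\V^-$, where $\V^+$ and $\V^-$ are spanned by the $e_j$ and the $\bar e_j$ with $j\le N$. Factor $u=u_Lu_P$, with $u_L$ block diagonal and $u_P$ having identity diagonal blocks. We make the invertible monomial change of variables
\[
\pi_z(j)=\prod_{z\le i<j}t_{i,z},\qquad t'_{j,z}=\pi_{z+1}(j)/\pi_z(j)\qquad(z+1\le j\le N),
\]
\[
\tau_{i,z}=\begin{cases}\pi_z(N)\,t_{N+i-n,z}&\text{if $\alpha_i$ is isotropic},\\ t_{N+i-n,z}&\text{otherwise}.\end{cases}
\]
Put
\begin{equation}\label{E0}
\E^0=B_NB_{N-1}\cdots B_2,\qquad B_j=\prod_{0<z\le j-1}(1+t'_{j,z}E_{z,z+1}),
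\end{equation}
with $z$ increasing in $B_j$. This is the product along a reduced word for the longest element of $A_{N-1}$, or of two copies of $A_{N-1}$ if $M$ is odd. Words for such products will be read from right to left.

\begin{lem}\label{corner}
We have $(-1)^N(e_{\lceil x\rceil},u_Pe_y)=((\E^0)^tJ\E^0)_{x,y}$. The chart of the word of $u$ extends the chart of the word of \eqref{E0}.
\end{lem}
\begin{proof}
Expand $ue_y$ as a sum over paths through the basis vectors. Consider the initial parts, from $e_y$ to $e_N$, of the paths which leave $e_N$ in column $y'$. If such a path is at $e_{j(z)}$ when it passes from column $z+1$ to column $z$, its weight telescopes to $\pi_{y'}(N)\prod_zt'_{j(z),z}$. So their total weight is $\pi_{y'}(N)\E^0_{y',y}$.

Suppose that the path then arrives at $\bar e_N$ in column $x'$. After multiplication by $u_L^{-1}$, the later factors cancel, and $\bar e_N$ is acted on by the inverse of the block diagonal part of the earlier ones. Since $f_j$ and $-\bar f_j$ are adjoint, pairing the result with $e_{\lceil x\rceil}$ gives $(-1)^N\pi_{x'}(N)\E^0_{x',x}$. The middle parts, from $e_N$ to $\bar e_N$, follow the routes. Together with the two factors $\pi$ they give $J_{x',y'}$.

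For the second statement, let $(j,z)$ be the vertex of the word of $u$ which begins at $t_{j,z}$. If $j<N$, its monomial is $t'_{j+1,z}/t'_{j,z}$ and its function $g$ kills every $\tau$. If $j$ corresponds to an isotropic $\alpha_i$, its monomial is $\tau_{i,z+1}/(\tau_{i,z}t'_{N,z})$. For $j\le N$, its function $g$ takes the value $\delta_{x,z+1}\delta_{j',j+1}-\delta_{x,z}\delta_{j',j}$ on $\pi_x(j')$. So among the $t'$ it is $1$ on $t'_{j,z}$ and $t'_{j+1,z}$, is $-1$ on $t'_{j,z-1}$ and $t'_{j+1,z+1}$, and is zero otherwise. When $M=2$, the node $N+1$ behaves in the same way as $N$. The remaining vertices involve only the $\tau$. This is the required form.
\end{proof}

\begin{prop}\label{transfer}
Let $\phi$ be a dual canonical basis element with $\phi(u)=Q(\E^0,\tau)$ for a polynomial $Q$. Let $\Xi_N$ be the part of $\Xi$ whose monomials $y$ involve only the $\tau_{i,z}$ with $0<z\le N$ and the $s_{k,z}$ with $n-k<z\le N-1$. Then $Q(\E,\tau)$, with the other $s_{k,z}$ set to zero, is simple for $\Xi_N$.
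\end{prop}
\begin{proof}
By Proposition \ref{can} and Lemma \ref{corner}, $Q(\E^0,\tau)$ is simple for an extension of the chart of \eqref{E0}. By Lemma \ref{braid}, we may replace \eqref{E0} by another reduced factorization. We take $C_1C_2\cdots C_{N-1}$, where $C_p$ is the product of elementary factors for $p-1<z\le N-1$ in decreasing order. Each $C_p$ is bidiagonal.

Now set the variables of $C_{N-1},\dots,C_{n+1}$ equal to zero, one at a time from the right. At each step the variable is the first of the word. It occurs in just one $y_v$, with exponent $-1$, so Lemma \ref{face} shows that simplicity is preserved. We are left with $C_1\cdots C_n=\E_n\cdots\E_1$. In this word the letters adjacent to $z$ which lie between $s_{k,z}$ and $s_{k+1,z}$ are those of $s_{k,z+1}$ and $s_{k+1,z-1}$. This gives the stated value of $g(s_{k,z})$. The values $g(\tau_{i,z})$ have not changed, and are read off from \eqref{word} for the word of $u$.
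\end{proof}

Translating $X$ and $Y$ only translates the variables of $D$. Hence any finite part of $\Xi$, together with the variables of $D$, can be placed inside some $\Xi_N$. Theorem \ref{main} therefore follows from the next statement.

\begin{prop}\label{basis}
Under the hypotheses of Theorem \ref{main}, the function on $\mathcal N$ obtained by substituting $T_{x,y}=(-1)^N(e_{\lceil x\rceil},u_Pe_y)$ in $D$ is a multiple of a dual canonical basis element.
\end{prop}
\begin{proof}
The module $V=\Lambda^N\V$ is irreducible, with lowest weight vector $\bar e_1\wedge\dots\wedge\bar e_N$. For $a$-element sets $X'$, $Y'$, let $v_{X',Y'}$ be obtained from this vector by contracting with the $e_{\lceil x\rceil}$, $x\in X'$, and then wedging with the $e_y$, $y\in Y'$. We have $\phi_v(u)=\phi_v(u_P)$ for all $v$. It follows that $\phi_{v_{X',Y'}}=\pm\det T_{X',Y'}$, with a sign depending only on $a$ and $N$. If $M$ is odd, all weight spaces of $V$ have dimension one, and (B1) finishes the proof.

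Let $M$ be even. The $v_{X',Y'}$ form the standard basis of a $GL(\V^+)$-submodule $\Lambda^a\otimes\Lambda^a\otimes\det^{-1}$ of $V$, where $\Lambda^j=\Lambda^j\V^+$.

Suppose that $d\le0$. If $X=\{N-a+1,\dots,N\}$, then $\det T_{X,Y}$ is up to sign a minor of $u$ itself, because $u_L$ is unitriangular. It is a matrix coefficient between extremal vectors of $\Lambda^a\V$. So $v_{X,Y}$ is a multiple of a basis vector, by (B3) and (B1). Now apply the highest non-zero powers of the raising operators at the nodes $1,2,\dots,N-1$, in that order. As long as $1\notin Y$, this translates $X$ and $Y$ by $-1$. By (B2), the result holds for all translates.

Suppose that $d>0$, and let $e=|X\setminus Y|=\min(a,d)$. Our hypothesis says that $e<r$. The vector $v=\sum_w\sgn(w)v_{wX,wY}$ is a highest weight vector for $GL(\V^+)$ with respect to any order which lists first $X\cap Y$, then the rest of $X\cup Y$, and then the other indices. So it is an extremal vector in a copy of $V'\otimes\det^{-1}$, where the diagram of $V'$ has two columns, of lengths $a+e$ and $a-e$. The group $SO(U)$ fixes $v$, and
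\begin{equation}\label{inv}
V^{SO(U)}\otimes\det=\bigoplus_j\Lambda^j\otimes\Lambda^j\ \oplus\ \bigoplus_j\Lambda^{j-r}\otimes\Lambda^{j+r}\otimes\Lambda^{2r}U .
\end{equation}
By Pieri's rule, $V'$ occurs once in the first sum. It occurs once in the second if $e\ge r$, and not at all if $e<r$. Thus $v$ is an extremal vector of a submodule of multiplicity one for the Levi subgroup $GL(\V^+)\times SO(U)$. By the first part of (B2), the highest weight vector of this submodule is a multiple of a basis vector. By the second part, so is $v$.
\end{proof}

\section{The exceptional rectangles}

It remains to consider $M=2r$, $a=r$ and $m>n$. Recall that $\xi_j=e^{\epsilon_j}$, and put
\[
S'(m)=s_{((m-n-1)^r)}(\xi_1^{\pm1},\dots,\xi_r^{\pm1})\prod_{j=1}^r\Bigl((\xi_j-\xi_j^{-1})\prod_{k=1}^n(e^{\delta_k}+e^{-\delta_k}+\xi_j+\xi_j^{-1})\Bigr),
\]
where the first factor is a Schur polynomial in $2r$ variables.

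\begin{thm}
In this case $\ch V_q(r,m)=\frac12\bigl(S(r,m)+S'(m)\bigr)$.
\end{thm}
\begin{proof}
Now $e=r$, and $V'$ occurs once in each sum of \eqref{inv}. The diagram automorphism $\sigma$, which exchanges $e_R$ and $\bar e_R$, permutes the upper global basis. It acts by $1$ on the first copy and by $-1$ on the second. By (B2), the two extremal vectors of the weight of $v$ span the same plane as two basis vectors, and $\sigma$ must exchange these. Their sum is proportional to $v$. The function attached to their difference is proportional to the determinant $D'$ of the $U$-components of the vectors $ue_y$, $y\in X\cup Y$.

As in Lemma \ref{corner}, these components are $\sum_{y'}v_{y'}\E^0_{y',y}$. Here $v_{y'}\in U$ depends only on the $\tau$, and is the sum over the paths which leave $e_N$ in column $y'$ and end in $U$. So Proposition \ref{transfer} applies to both basis vectors. After $\E^0$ is replaced by $\E$, the polynomial $D'$ is independent of $N$ and is compatible with translation, since each column acts on $U$ with determinant one.

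The weight of the monomial $\mm$ of Lemma \ref{lead} is larger than that of $\sigma\mm$, and $\mm$ has coefficient $1$ in $D$. It follows that $D=\Theta(\mm)+\Theta(\sigma\mm)$, and that $D'$ is proportional to $\Theta(\mm)-\Theta(\sigma\mm)$. Writing $\chi=\ch V_q(r,m)$, we get
\[
\chi+\sigma\chi=S(r,m),\qquad\chi-\sigma\chi\doteq\ch D',
\]
where $\doteq$ denotes equality up to a non-zero scalar and a monomial.

Let $h\in SO(U)$ be diagonal, with entries $\xi_j^{\pm1}$. Under $\ch$, the column $z$ acts on $U$ as $h^zAh^{-z}$ for a fixed unitriangular $A$. Hence $\ch v_y=B^yv_0$, where $B=hA$ and $v_0=e_{N+1}$; if $r=1$ we take $v_0=e_R+\bar e_R$ instead. Therefore
\[
\ch D'=\prod_k\det(1+e^{\delta_k}B^{-1})\cdot\det(B^yv_0)_{y\in X\cup Y}.
\]
Decompose $v_0=\sum v_\xi$ into eigenvectors of $B$, where $\xi$ runs over the $\xi_j^{\pm1}$. The last determinant is then $\det(\xi^y)\det(v_\xi)$, and $\det(v_\xi)^2=\pm\prod_\xi(v_{\xi^{-1}},v_\xi)$. For $k>0$ we have $(v_0,B^kv_0)=\pm\ch J_{x,x+k}$. Expanding the generating function in the proof of Lemma \ref{lead} in partial fractions gives
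\[
(v_{\xi^{-1}},v_\xi)\doteq(\xi-\xi^{-1})\prod_{\xi'\ne\xi}(\xi-\xi')^{-1}.
\]
Thus $\det(v_\xi)$ is, up to $\doteq$, the quotient of $\prod_j(\xi_j-\xi_j^{-1})$ by the Vandermonde determinant of the $\xi$.

The set $X\cup Y$ consists of two blocks of $r$ consecutive integers, with $d-r=m-n-1$ integers between them. Hence $\chi-\sigma\chi\doteq S'(m)$. Both sides have leading term $e^\lambda$, so they are equal.
\end{proof}

We close with examples. For $\osp(2n+4|2n)$ we have $\kappa=1$, and Theorem \ref{main}(ii) gives
\[
\ch V_q(2,1)=H_1^2-H_2-1=h_1^2-h_2 .
\]
This is the character of the adjoint representation; the trivial constituent predicted by \eqref{naive} is absent. For $\osp(4|2)$ it is present, and $\dim V_q(2,1)=17+1$. For the same algebra $S(2,2)=H_2^2-H_1H_3-H_1^2$, and so $\dim V_q(2,2)=30$.

\end{document}
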